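\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[Non-resultant systems and cusp forms]{Cohomology of spaces of non-resultant systems and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $3\le k\le n$ and large $d$, we find the exact range in which the space of non-resultant systems of $n$ complex forms of degree $d$ in $k$ variables has the same rational cohomology as the corresponding space of equivariant maps of spheres. The range ends in degree $6(n-1)d-O(1)$, where the cusp forms of weight $3d$ or $3d+1$ appear. Hence the number of such systems over ${\mathbb F}_q$ is not a polynomial in $q$, and the moduli spaces of endomorphisms of large degree of projective spaces of dimension at least two are not rationally acyclic. For holomorphic maps from an arbitrary projective variety to projective space, we prove a stable range governed by its curves of positive genus and not by its dimension.
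\end{abstract}

\keywords{Resultant, equivariant map, Stiefel manifold, spectral sequence, cusp form}

\subjclass[2020]{55R80, 14F45, 37P45}

\maketitle

\section{Main theorems}

A system of $n$ complex forms of degree $d$ in $k$ variables is {\em non-resultant} if its only zero is the origin. It defines a holomorphic map $\C P^{k-1}\to\C P^{n-1}$, and also a map $f:S^{2k-1}\to S^{2n-1}$ with $f(\lambda z)=\lambda^df(z)$ for $|\lambda|=1$. All homology groups below are rational, and all curves are reduced.

\begin{definition}\rm
Let $X\subset\C P^{k-1}$ be a projective variety of dimension $m$, where $1\le m<n$. Denote by $E_d(X,n)$ the space of continuous nowhere vanishing sections of $\OO_X(d)^n$, and by $R_d(X,n)$ its subspace of sections given by forms of degree $d$. For $X=\C P^{k-1}$ we write $E_d(k,n)$ and $R_d(k,n)$.
\end{definition}

The space $E_d(k,n)$ is homotopy equivalent to the space of all equivariant maps of spheres as above. Vassiliev \cite{hopf} proved that the restriction map
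\begin{equation}\label{res}
H^i(E_d(X,n))\to H^i(R_d(X,n))
\end{equation}
is bijective for $X=\C P^{k-1}$ and $d=1$, so that $E_1(k,n)$ has the cohomology of the Stiefel manifold $V_k(\C^n)$. The cohomology of $E_d(k,n)$ is the same for all $d$, see \cite{MR,GG}. We study the map (\ref{res}) for large $d$.

\begin{theorem}\label{t1}
Suppose that $H^1(C,\OO_C)=0$ for all curves $C\subset X$ of degree less than $\gamma$; this always holds for $\gamma=3$. Then the map $(\ref{res})$ is bijective for
$$i<2(n-1)\gamma d-c,$$
where $c$ does not depend on $d$.
\end{theorem}

Put
$$
(\iota,w)=\begin{cases}\big(6(n-1)d-2n-6k+2,\ 3d+1\big)&\text{for odd }d,\\
\big(6(n-1)d-6k-1,\ 3d\big)&\text{for even }d.\end{cases}
$$
Let $s_w$ be the dimension of the space of cusp forms of weight $w$ for $SL_2({\mathbb Z})$. Let ${\mathbb S}_w$ be their Eichler--Shimura Hodge structure. It has dimension $2s_w$ and types $(w-1,0)$, $(0,w-1)$.

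\begin{theorem}\label{t2}
Let $3\le k\le n$, $X=\C P^{k-1}$, and let $d$ be sufficiently large with respect to $k$ and $n$.

1. The map $(\ref{res})$ is bijective for $i<\iota$ and is not surjective for $i=\iota$.

2. The group $H^\iota(R_d(k,n))$ has exactly one non-zero graded piece of odd weight, and this piece is a Tate twist of ${\mathbb S}_w$.

3. The number of points of $R_d(k,n)$ over ${\mathbb F}_q$ is not a polynomial in $q$, even if finitely many characteristics are excluded.
\end{theorem}

\begin{theorem}\label{t3}
There is an absolute constant $d_0$ such that for all $d\ge d_0$ and all $3\le k\le n$ the mixed Hodge structure $H^*(R_d(k,n))$ is not of Tate type, and
$$\dim H^*(R_d(k,n))\ge(1+2s_w)^{\lfloor k/3\rfloor}\dim H^*(V_k(\C^n)).$$
\end{theorem}

\begin{corollary}\label{dyn}
Let $M_d(k)$, $k\ge3$, be the space of conjugacy classes of holomorphic endomorphisms of $\C P^{k-1}$ of algebraic degree $d$. If $d\ge d_0$, then $\dim H^*(M_d(k))\ge(1+2s_w)^{\lfloor k/3\rfloor}>1$. If $d$ is large with respect to $k$, then the first non-zero reduced cohomology group of $M_d(k)$ has degree $\iota$, where $n=k$.
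\end{corollary}

\noindent
{\bf Remarks.}
1. The stability theorem of Segal \cite{segal} was extended to maps of projective spaces by Mostovoy \cite{most}, and to all smooth $X$ by Aumonier \cite{aum}. Their results are integral, and their range is at most $(2n-2m-1)\delta d+O(1)$, where $\delta$ is the least degree of a curve in $X$. In Theorem \ref{t1} one can always take $\gamma\ge\delta$. For self-maps of $\C P^m$ the known range was $d+O(1)$, and the true rational one is $6md-O(1)$. By the Gysin sequence, statement 1 of Theorem \ref{t2} holds also for the spaces of holomorphic and continuous maps $\C P^{k-1}\to\C P^{n-1}$, which are obtained from ours by factoring out $\C^*$.

\noindent
2. The problem list \cite{GW} records, before its Question 29, that the rational homology and the point counts of these spaces of holomorphic maps seemed to be independent of $d$. Theorems \ref{t2} and \ref{t3} refute this. Corollary \ref{dyn} contrasts with the theorem of Bergeron, Filom and Nariman \cite{BFN} that $M_d(2)$ is rationally acyclic for all $d\ge2$.

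\noindent
3. We start from Vassiliev's resolutions of discriminants \cite{how}. The role of plane cubics has a precedent in the work of Banerjee \cite{ban}. He found them, and the cohomology of the moduli space of elliptic curves, in the error term for the class of the space of smooth hypersurfaces in the Grothendieck ring.

\noindent
4. We do not make $c$ and $d_0$ explicit.

\section{Preliminaries}

Fix a natural number $e$, to be chosen later. The word ``bounded'' and the symbol $O(1)$ refer to constants depending only on $X$, $n$ and $e$, and $d$ is assumed to be large. Let $W$ be the space of restrictions to $X$ of forms of degree $d$.

\begin{definition}\rm
The {\em rank} $\rho(Z)$ of a set $Z\subset X$ is the codimension of the subspace of $W$ vanishing on $Z$. The common zero set of this subspace is the {\em span} of $Z$. A {\em flat} is a set equal to its span. A point $p\in Z$ is {\em free} in $Z$ if some element of $W$ vanishes on $Z\setminus p$ but not at $p$. A flat is {\em cyclic} if it has no free points.
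\end{definition}

A closed set is a flat if the sum of the degrees of its components is at most $d$. Flats of a given rank are regarded as points of a Grassmannian.

We write $\bar C_*$ and $\bar H_*$ for Borel--Moore chains and homology. For a difference of two compact semialgebraic sets we use the singular chains of the pair. The superscript $\pm$ denotes the {\em sign part}, on which transpositions of points act by $-1$. Tuples with repeated points carry no sign homology, so they can be added or discarded at will. The symbol $[t]$ raises degrees by $t$. For a flat $Y$ put
$$A_h(Y)=\bigoplus_{t\ge0}\bar C^\pm_*\big(\{x\in Y^t:\rho(x)=h\}\big)[t],\qquad \Lambda_h(Y)=C^\pm_*(Y^h)[h].$$
The differential of $A_h$ is the boundary operator plus the alternating sum of the maps that forget one point. Only finitely many $t$ contribute to any given degree.

Concatenation of tuples makes $A=\bigoplus A_h$ and $\Lambda=\bigoplus\Lambda_h$ into commutative differential algebras. The algebra $H(\Lambda)$ is freely generated by $H_*(Y)[1]$. Denote by $\tilde A$ the cone of the obvious map $\Lambda\to A$. The index $h$ is called the rank, and the {\em level} of a class of rank $h$ and degree $q$ is the number $2nh-q$.

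A subquotient of such a complex defined by a condition on tuples is called a {\em part} of it. We use the Leray spectral sequence in the following form.

\smallskip
\noindent
(L) {\em Suppose that the tuples of a part are mapped to a semialgebraic set $B$, compatibly with the differential. If the parts over all points of $B$ are acyclic, then so is the whole part. If they have no homology above degree $a$, then the whole part has none above degree $a+\dim_{\mathbb R}B$.}
\smallskip

\noindent
Indeed, the dual complex computes the compactly supported cohomology of a complex of constructible sheaves on $B$, whose stalks are given by base change. For algebraic conditions, our complexes are total complexes of diagrams of algebraic varieties. Their homology then carries mixed Hodge structures, which are respected by the spectral sequences below \cite{del,saito}.

\begin{lemma}\label{crude}
All homology classes of $A_h(X)$ have level at least $h$.
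\end{lemma}

\noindent
{\it Proof.} For a flat $Y$, let $\beta_h(Y)$ be the real dimension of the set of $h$-tuples of rank $h$ in $Y$. We prove by induction on $h$ that $A_h(Y)$ has no homology above degree $h+\beta_h(Y)$. This suffices, because $\beta_h(X)\le2mh$ and $m<n$. The case $h=0$ is obvious.

Let $F$ be a flat of rank $h>0$. The complex of all tuples in $F$ is acyclic, since adding a fixed point contracts it. Its filtration by rank has quotients $A_{h'}(F)$, $h'\le h$. Any independent tuple extends to a spanning one, so $\beta_{h'}(F)\le\beta_h(F)$. Hence the assertion for $A_h(F)$ follows from the inductive hypothesis.

For general $Y$, send each tuple to its span $F$. The part over $F$ is $A_h(F)$. The flats $F\subset Y$ with $\beta_h(F)=\beta$ form a set of dimension at most $\beta_h(Y)-\beta$, and (L) applies. \hfill$\Box$

\begin{proposition}\label{ss}
1. There is a spectral sequence converging to $H^*(R_d(X,n))$ with first term $\bigoplus_hH(A_h(X))(-nh)$, in which a class of level $i$ contributes to $H^i$.

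2. If $\tilde A(X)$ has no homology of level less than $i_0$, then the map $(\ref{res})$ is bijective for $i<i_0$.
\end{proposition}

\noindent
{\it Proof.} Let ${\mathcal Z}_t$ be the set of pairs $(x,f)\in X^t\times W^n$ such that $f$ vanishes at all points of $x$. The sum of the complexes $\bar C^\pm_*({\mathcal Z}_t)[t]$, $t\ge0$, with the forgetful differential, is the augmented simplicial resolution of the resultant. Its part over $f$ is $\Q$ if $f$ has no zeros and is acyclic otherwise. So it computes $\bar H_*(R_d(X,n))$. Filter it by $\rho(x)$. The systems vanishing on a tuple of rank $h$ form a subspace of codimension $nh$ that depends only on its span. The Thom isomorphism and Poincar\'e duality give statement 1.

This construction and Lemma \ref{crude} apply equally to the space $W_s\supset W$ of sections $|z|^{-2s}P(z,\bar z)$, where $P$ has bidegree $(d+s,s)$. Any $s+1$ points are independent for $W_s$. So its complexes $A_h$ are quasi-isomorphic to $\Lambda_h$ for $h\le s$, and the other ranks have level greater than $s$.

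For an inclusion of two such linear systems, restriction in cohomology is Poincar\'e dual to the cap product with the Thom class of the smaller one. This product acts on the resolutions and does not increase the rank. Over the tuples whose rank is the same for both systems the intersection is transversal. Hence the induced map of first terms is the obvious map of the complexes $A_h$.

It follows that the cohomology of the space of non-vanishing elements of $W_s^n$ stabilizes as $s$ grows. By the Stone--Weierstrass theorem the limit is $H^*(E_d(X,n))$. So in any finite range the cone of the restriction from $E_d(X,n)$ to $R_d(X,n)$ has a spectral sequence with first term $H(\tilde A(X))$. \hfill$\Box$

\section{Reduction to curves}

First we divide $A$ by the stable classes. Put
$$K_h(Y)=\bigoplus_{t,r\ge0}\bar C_*\big(\{(x,y)\in Y^t\times Y^r:\rho(x)+r=h\}\big)[t+2r],$$
where we take the sign part with respect to $x$ and the invariant part with respect to $y$. The differential is that of $A$ plus the sum of the maps that move one point of $y$ to $x$. Thus $K=\bigoplus K_h$ is the Koszul complex computing $A\otimes^L_\Lambda\Q$. We have $K_0=\Q$, and $\tilde K=\bigoplus_{h>0}K_h$ computes $\tilde A\otimes^L_\Lambda\Q$.

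Filtering $K$ by $r$, and filtering $A=A\otimes^L_\Lambda\Lambda$ by the rank in the last factor, we get spectral sequences
\begin{equation}\label{kos1}
H(\tilde A)\otimes\Sym(H_*(Y)[2])\Longrightarrow H(\tilde K),
\end{equation}
\begin{equation}\label{kos2}
H(\tilde K)\otimes H(\Lambda)\Longrightarrow H(\tilde A),\qquad H(K)\otimes H(\Lambda)\Longrightarrow H(A).
\end{equation}
They preserve the rank, and the generators of the symmetric algebra have rank one. All classes in $H(\Lambda_h)$ with $h>0$ have positive level.

By the span of $(x,y)$ we mean the span of all its points. For a tuple in $K_h$ it has rank at most $h$.

\begin{lemma}\label{free}
If a flat $F$ is not cyclic, then the part of $K(X)$ formed by the tuples with span $F$ is acyclic. Hence any part defined by a condition on the span is acyclic if no cyclic flat satisfies this condition.
\end{lemma}

\noindent
{\it Proof.} Let $p$ be free in $F$. A tuple spans $F$ if and only if it contains $p$ and its other points span the flat $F\setminus p$. Adding $p$ to a subset of $F\setminus p$ raises the rank by one. So our part is the tensor product of the part for $F\setminus p$ and of $\tilde K(\{p\})$. The latter has a basis $u^r,au^{r-1}$, $r\ge1$, with $\partial u^r=rau^{r-1}$, and is acyclic. For the last assertion, filter by the rank of the span and apply (L). \hfill$\Box$

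\begin{lemma}\label{interp}
For any $b$ there is $c(b)$ with the following property for all $d\ge c(b)$. Let $Y$ be a union of curves and points of total degree at most $b$, let $Z\subset Y$, and let $p\in Z$ lie on only one component $Y_1$ of $Y$. If $Y_1$ is a point, or if $|Z\cap Y_1|\le d\deg Y_1-c(b)$, then $p$ is free in $Z$.
\end{lemma}

\noindent
{\it Proof.} Some form of degree $b$ vanishes on the other components but not at $p$. If $Y_1$ is a curve, we need also a form of degree $d-b$ separating $p$ from the rest of $Z\cap Y_1$. By Serre duality on $Y_1$, the group $H^1(I_{Z\cap Y_1}(d-b))$ vanishes when $(d-b)\deg Y_1-|Z\cap Y_1|>2p_a(Y_1)-2$. Curves of degree at most $b$ form a bounded family. So their genera are bounded, and for large $d$ all sections of $\OO_{Y_1}(d-b)$ come from forms. \hfill$\Box$

\begin{lemma}[cf. \cite{ban}]\label{CB}
Any non-empty cyclic flat $F$ of rank at most $ed$ lies in a curve $C(F)\subset X$ of degree at most $e$, each component $C_i$ of which contains at least $d\deg C_i-O(1)$ points of $F$. Any curve of degree at most $e$ that contains $F$ contains $C(F)$.
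\end{lemma}

\noindent
{\it Proof.} The flat $F$ is a union of {\em circuits}, i.e. minimal dependent sets, and each of them has at most $ed+1$ points. Let $S$ be such a circuit and $\eta$ its Hilbert function.

The linear relation among the points of $S$ has non-zero coefficients. It defines a non-degenerate bilinear form on $\C^S$, for which the forms of degrees $a$ and $d-a$ are orthogonal. This gives the inequality $\eta(a)+\eta(d-a)\le|S|=\eta(d)+1$ of \cite{GKR}.

The first difference of $\eta$ is at most $5e$ somewhere between $d/4$ and $d/2$. It is the Hilbert function of a standard graded algebra. By Macaulay's theorem such a function does not increase after any argument $t$ at which it is at most $t$. Therefore $\eta(a)\le1+5ea$ for $a\le d/2$.

For $a=10e$ this gives $\eta(a)<\binom{a+2}2$. A variety of dimension at least two imposes at least $\binom{a+2}2$ conditions on forms of degree $a$. So the forms of degree $a$ vanishing on $S$ define a union of curves and points. By B\'ezout's theorem its total degree is at most $b=a^{k-1}$.

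No point of $S$ is free in $S$. By Lemma \ref{interp} we can delete, one by one, all isolated points of this union and all components $C_i$ with $|S\cap C_i|\le d\deg C_i-c(b)$, and the rest will still contain $S$.

Let $C(F)$ be the union of the remaining components over all circuits. They lie in $X$ by B\'ezout's theorem. If their total degree exceeded $e$, some of them would have total degree between $e+1$ and $e+b$. By Lemma \ref{interp} these would contain $(e+1)d-O(1)>ed$ independent points of $F$, which is impossible. The last assertion follows again from B\'ezout's theorem. \hfill$\Box$

\begin{definition}\rm
Let $C=\bigcup C_i$ be a curve of degree at most $e$. Choose a set $\Delta\subset C$ of bounded size that contains all singular points and meets all components, and put $U_i=C_i\setminus\Delta$. Denote by $N_h(C)$ the part of $K_h(C)$ formed by the tuples $(x,y)$ that meet every $U_i$.
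\end{definition}

\begin{proposition}\label{curves}
For $0<h\le ed$ there is a spectral sequence converging to $H(K_h(X))$ with first term $\bigoplus_{j=1}^eH(N_{h,j})$. Here $N_{h,j}$ is a complex lying over the variety of curves $C\subset X$ of degree $j$, and its part over $C$ is quasi-isomorphic to $N_h(C)$.
\end{proposition}

\noindent
{\it Proof.} Let $\Phi_j$ be the part of $K_h(X)$ formed by the tuples that lie in some curve $C\subset X$ of degree at most $j$. This is a condition on the span, and it is closed because Chow varieties are compact. So the $\Phi_j$ are subcomplexes. By Lemmas \ref{free} and \ref{CB}, the quotient $K_h(X)/\Phi_e$ is acyclic.

Define $N_{h,j}$ like $K_h$, using the triples $(C,x,y)$ in which $C$ is an effective $1$-cycle of degree $j$ on $X$, and $(x,y)$ lies in $C$ but not in $\Phi_{j-1}$. Such a cycle is necessarily reduced. Forgetting $C$ is a proper map, and it gives a morphism $N_{h,j}\to\Phi_j/\Phi_{j-1}$.

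This morphism is a quasi-isomorphism over each span $F$. Indeed, if $F$ is not cyclic, then both sides are acyclic. If $F$ is cyclic, then $C=C(F)$ is unique.

Finally, a cyclic flat $F\subset C$ lies in no curve of smaller degree if and only if $C(F)=C$, that is, if and only if it meets every $U_i$. By Lemma \ref{free}, the part of $N_{h,j}$ over $C$ is quasi-isomorphic to $N_h(C)$. \hfill$\Box$

\section{The contribution of one curve}

We keep the notation $C$, $\Delta$, $U_i$. The variety in the next lemma has real dimension about $2|t|$, so the lemma is a statement of square-root cancellation. For related results on polynomials over finite fields see \cite{sawin}.

\begin{lemma}\label{abel}
Let $M$ be a line bundle on $C$, let $t_i\ge0$, and $|t|=\sum t_i$. Denote by $Q$ the set of tuples $x\in\prod U_i^{t_i}$ whose divisor defines $M$. Then $\bar H^\pm_q(Q)=0$ for $q>|t|+O(1)$.
\end{lemma}

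\noindent
{\it Proof.} We use compactly supported cohomology. Regard the Lie algebra ${\mathfrak g}=H^1(\OO_C)$ of $\Pic(C)$ as a real vector space. Let $\Pi$ be the set of pairs $(x,v)\in\prod U_i^{t_i}\times{\mathfrak g}$ such that $\OO_C(x)\simeq M\otimes\exp v$. It is a covering of $\prod U_i^{t_i}$, and $Q$ is its subset $\{v=0\}$. Put
$$Y=\{(x,v,\ell)\in\Pi\times{\mathfrak g}^*:\ \ell(v)\ge0\}.$$
The fiber of $Y\to\Pi$ is ${\mathfrak g}^*$ over the points of $Q$. Over the other points it is a closed half-space, which has no compactly supported cohomology. Hence $H_c^q(Q)=H_c^{q+\dim{\mathfrak g}}(Y)$. Projecting $Y$ to ${\mathfrak g}^*$, we see that it is enough to prove the vanishing for each fiber $Y_\ell$.

Locally on $\Pi$ we have $\ell(v)=\sum_\nu\operatorname{Re}\int^{x_\nu}\omega$, where $\omega$ is a section of the dualizing sheaf of $C$. On the normalization of $C_i$ it is a meromorphic differential with poles only over $\Delta$. The genus and the orders of the poles are bounded.

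If $\omega\ne0$ on $C_i$, then $U_i$ can be divided into $O(1)$ cells, each of which is mapped by $\int\omega$ homeomorphically onto a relatively open convex subset of $\C$. To do this, mark the zeros of $\omega$, the points over $\Delta$ that are not poles, and one more point. If there are no poles, take a triangulation by saddle connections \cite{MS}. Otherwise cut along the rays of a generic direction issuing from the marked points; the pieces are strips and half-planes \cite{streb,boissy}. If $\omega=0$ on $C_i$, take any division into $O(1)$ cells.

Over a product of cells the covering $\Pi$ is trivial, and $\ell(v)$ is an affine function on each sheet. So the intersection of a sheet with $Y_\ell$ has no compactly supported cohomology unless it is the whole sheet. Suppose that some $2$-cell occurs in the product twice. The transposition of these two factors has a fixed point in every sheet, so it preserves the sheet and its orientation. Such products give no sign cohomology. All other products have dimension at most $|t|+O(1)$. \hfill$\Box$

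\begin{proposition}\label{one}
Let $C$ be a curve of degree $j\le e$.

1. $H_q(N_h(C))=0$ unless $h\ge jd-O(1)$ and $q\le4h-2jd+O(1)$.

2. All complexes $N_h(C)$ are acyclic if $H^1(\OO_C)=0$, and also if $C$ is a plane cubic with a singular point that is not a node.
\end{proposition}

\noindent
{\it Proof.} Put $d_i=d\deg C_i$. Let $t_i$ and $r_i$ be the numbers of points of $x$ and $y$ in $U_i$, and let $\tau_i=t_i+r_i\ge1$. By Lemma \ref{interp} there is a constant $c$ such that the points of $x$ in $U_i$ are free in $x$ if $t_i<d_i-c$. Call the index $i$ {\em light} in this case, and {\em heavy} otherwise.

Filter $N_h(C)$ successively by the numbers $\tau_i$, by the number of points of $y$ in $\Delta$, by the set of heavy indices, and by the numbers $t_i$ for heavy $i$. Up to repeated points of $x$, each graded piece is a tensor product of complexes of three kinds. Their ranks and degrees add.

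(a) The points of $y$ in $\Delta$ and in the heavy $U_i$. Each of them adds $1$ to the rank and at most $4$ to the degree.

(b) For each light $i$, the terms with $t<d_i-c$ of the Koszul complex
$$\bigoplus_{t+r=\tau_i}\bar C^\pm_*(U_i^t)[t]\otimes\Sym^r(\bar C_*(U_i)[2]).$$
This factor has rank $\tau_i$. The entire Koszul complex is acyclic, so the homology of our factor is that of the terms with $t\ge d_i-c$, shifted by one. Since $\bar H_2(U_i)$ is one-dimensional, $\bar H^\pm_*(U_i^t)$ vanishes above degree $t+1$. Hence the factor is acyclic unless $\tau_i\ge d_i-c$, and it has no homology above degree $4\tau_i-2d_i+O(1)$.

(c) The set $x'$ of points of $x$ in the heavy $U_i$, together with the set $\Sigma$ of points of $x$ in $\Delta$. The rank $h'=\rho(x'\cup\Sigma)$ is fixed. If $t_i>d_i$ for some $i$, then the span of $x'$ contains $C_i$, and hence a point of $\Delta$. Adding this point to $\Sigma$ contracts the part over $x'$, so the factor is acyclic by (L).

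Otherwise $|x'|$ and $h'$ are both equal to $d'+O(1)$, where $d'$ is the sum of the $d_i$ over heavy $i$. For fixed $\Sigma$, the number
$$\rho(x'\cup\Sigma)=h^0(\OO_C(d))-h^0\big(I_\Sigma(d)\otimes\OO_C(-x')\big)$$
depends only on the class of $x'$ in $\Pic(C)$, and this group has bounded dimension. By Lemma \ref{abel} and (L), the factor has no homology above degree $2d'+O(1)=4h'-2d'+O(1)$.

Adding these estimates, we get statement 1.

If $H^1(\OO_C)=0$, then $\Pic(C)$ is discrete, the components of $C$ are smooth and rational, and the incidence graph of components and singular points is a forest. Taking a leaf for $C_1$, we can choose $\Delta$ so that $U_1\simeq\C$. For the cubics in statement 2 let $\Delta$ be the singular point. Then $U_1\simeq\C$, and $U_1$ maps isomorphically to a component of $\Pic(C)$, which is a translate of the additive group.

In both cases the factor (b) for $i=1$ is acyclic, because $\C^t$ has no sign homology for $t\ge2$. If the index $1$ is heavy, fix the points of $x'$ outside $U_1$ and the class of $x'$ in $\Pic(C)$. The remaining points run over $\C^{t_1}$, over a hyperplane $\sum x_\nu=\text{const}$, or over the empty set. None of these has sign homology, so the factor (c) is acyclic. \hfill$\Box$

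\begin{corollary}\label{level}
For $j\le e$ and $h\le ed$, all homology classes of $N_{h,j}$ have level at least $2(n-1)jd-O(1)$.
\end{corollary}

\noindent
{\it Proof.} The variety of curves of degree $j$ has bounded dimension. By (L), the level is at least $(2n-4)h+2jd-O(1)$, where $h\ge jd-O(1)$. \hfill$\Box$
\medskip

\noindent
{\it Proof of Theorem \ref{t1}.} Take $e=2(n-1)\gamma$. For $j<\gamma$ the complexes $N_{h,j}$ are acyclic by Proposition \ref{one}. By Proposition \ref{curves}, Corollary \ref{level} and (\ref{kos2}), all classes of $\tilde A_h(X)$ with $h\le ed$ have level at least $ed-O(1)$. For $h>ed$ the same follows from Lemma \ref{crude}. It remains to apply Proposition \ref{ss}. \hfill$\Box$

\section{Plane cubics}

In this section $X=\C P^{k-1}$, $3\le k\le n$, $e=8(n-1)$ and $D=3d$.

The only curves of degree at most three with $H^1(\OO_C)\ne0$ are the plane cubics. So below the level $8(n-1)d-O(1)$ all homology of $\tilde K(X)$ comes from the plane cubics that are smooth or are {\em cycles} of $s=1,2,3$ rational curves. The cycles are the nodal cubic, a conic with a secant line, and the triangle.

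Let $C$ be one of these cubics. It has rank $D$, and its dualizing sheaf is trivial. Its proper subcurves contribute nothing, so $N_h(C)$ is quasi-isomorphic to $K_h(C)$ for $0<h\le ed$. Denote by $B(C)$ the variety of reduced divisors in $|\OO_C(d)|$, and by $\pm\Q$ the sign local system on it.

\begin{lemma}\label{circ}
The complex $N_h(C)$ is acyclic for $h<D-1$, and
$$H_q(N_{D-1}(C))=\bar H_{q-D}(B(C),\pm\Q).$$
\end{lemma}

\noindent
{\it Proof.} Let $F$ be a cyclic flat with $C(F)=C$ and $\rho(F)<D$. Some non-zero section $g$ of $\OO_C(d)$ vanishes on $F$.

Suppose that the union $C'$ of the components on which $g$ vanishes is not empty, and let $C''$ be the residual curve. The sections vanishing on $C'$ are the sections of a line bundle $M$ on $C''$. The zero scheme $Z$ of $g$ as a section of $M$ satisfies $H^1(I_Z\otimes M)=H^1(\OO_{C''})=0$. So the points of $F\setminus C'$ are free in $F$, a contradiction.

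Thus $g$ has a zero scheme $Z$ of length $D$, and $I_Z(d)\simeq\OO_C$. For a proper subscheme $Z'\subset Z$, the group $H^1(I_{Z'}(d))$ is dual to $\operatorname{Hom}(I_{Z'}(d),\OO_C)=0$. So $Z'$ is independent, and $F=Z\in B(C)$. Conversely, the same argument shows that any $F\in B(C)$ is a flat and a circuit of rank $D-1$.

Tuples spanning such an $F$ do not occur in $K_h$ for $h<D-1$. In $K_{D-1}$ they are of two kinds. Those consisting of $D-1$ distinct points form an acyclic Koszul complex. The only other one is $x=F$, $y=\emptyset$, which has degree $D$. \hfill$\Box$
\medskip

The next calculation is close to that of Kallel and Milgram \cite{KM} for holomorphic maps of an elliptic curve.

\begin{lemma}\label{smooth}
Let $C$ be smooth and $\V=H_1(C)$. Then $H(\tilde K(C))$ consists of two groups: $\Sym^{D-1}\V$ of rank $D-1$ and degree $2D-1$, and $\Sym^{D-2}\V\otimes\bigwedge^2\V$ of rank $D$ and degree $2D+2$.
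\end{lemma}

\noindent
{\it Proof.} We have $H(\Lambda(C))=\bigwedge[a,b]\otimes\Sym\V$, where $a$, $\V$, $b$ have degrees $1$, $2$, $3$. Let ${\mathfrak m}$ be the ideal generated by $\V$. We show that
\begin{equation}\label{ell}
H(A(C))=H(\Lambda(C))/{\mathfrak m}^{D-1}.
\end{equation}

Any $D-1$ points of $C$ are independent. So $\tilde A_h$ is acyclic for $h<D-1$, and $\tilde A_{D-1}$ is formed by the variety $T\subset C^D$ of ordered divisors in $|\OO_C(d)|$. Its homology is $\bigwedge^*(\V\otimes St)$, where $St$ is the standard $(D-1)$-dimensional representation of the symmetric group. The product $\bigwedge^\alpha St\otimes\bigwedge^\beta St$ contains the sign representation once if $\alpha+\beta=D-1$, and does not contain it otherwise. Hence $H^\pm_*(T)$ is $\Sym^{D-1}\V$ in degree $D-1$.

Forgetting a point identifies $T$ with $C^{D-1}$. So the boundary map embeds $H^\pm_*(T)$ into $H(\Lambda_{D-1})$. This map is $GL(\V)$-equivariant, so its image is the summand $\Sym^{D-1}\V$. This proves (\ref{ell}) in ranks less than $D$.

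The complex of all tuples in $C$ is acyclic, and the first differential of its rank spectral sequence is $\partial/\partial a$. On the sum of the terms of rank less than $D$, the homology of this differential is $b\Sym^{D-2}\V$. So $H(A_D)$ maps isomorphically onto this space, that is, $H(A_D)=ab\Sym^{D-2}\V$. This completes the proof of (\ref{ell}).

In the ring $\Sym\V$, the ideal ${\mathfrak m}^{D-1}$ has generators $\Sym^{D-1}\V$ and relations $\Sym^{D-2}\V\otimes\bigwedge^2\V$. So $\operatorname{Tor}^{H(\Lambda)}(H(A),\Q)$ consists of $\Q$ and the two groups in the statement. They have different ranks, so the Eilenberg--Moore spectral sequence converging to $H(K)$ degenerates. \hfill$\Box$

\begin{lemma}\label{cycle}
If $C$ is a cycle of $s$ rational curves and $r\ge0$, then $K_{D-1+r}(C)$ has no homology above degree $2D+s-2+4r$. The homology of the part of $N_{h,3}$ over all such cubics is of Tate type.
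\end{lemma}

\noindent
{\it Proof.} Let $\Delta$ be the set of nodes, so that $U_i\simeq\C^*$. A divisor in $B(C)$ has $d_i$ points in $U_i$. The products $\lambda_i$ of their coordinates satisfy one relation $\prod\lambda_i=\text{const}$. For fixed $\lambda_i$ the points of $U_i$ run over a torus with homology $\bigwedge^*St$, whose sign part lies in the middle degree $d_i-1$. Hence
\begin{equation}\label{top}
\bar H_q(B(C),\pm\Q)=0\quad\text{for }q>(D-s)+2(s-1).
\end{equation}
By Lemma \ref{circ} this is our estimate for $r=0$. By (\ref{kos2}), $\tilde A_{D-1}$ satisfies the same estimate, and $\tilde A_h$ is acyclic for $h<D-1$.

The complex $\Lambda_h(C)$ has no homology above degree $2h+s$. So the complexes $A_h$ with $h<D$ have none above degree $2D+s-2$. Since the complex of all tuples is acyclic, $A_D$ has none above degree $2D+s-1$. For $h>D$ we have $A_h=0$. Therefore, for $r\ge1$, the complex $\tilde A_{D-1+r}$ has no homology above degree $2D+s-1+2r\le2D+s-2+4r$. The generators of the symmetric algebra in (\ref{kos1}) have degree at most $4$, and the estimate follows.

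Divide the tuples according to the positions of their points in the $U_i$ and $\Delta$, and according to the rank. Up to repeated points of $x$, the rank then depends only on a class in $\Pic(C)$, whose identity component is $\C^*$. So each stratum is the preimage of a finite or cofinite set under a character of a torus. The cubics of a given type form one orbit of $GL_k$. The homology of such strata, and of homogeneous spaces of $GL_k$, is of Tate type. \hfill$\Box$
\medskip

Let $P$ be the variety of linear embeddings $\C P^2\to\C P^{k-1}$. It is a homogeneous space of $GL_k$ of complex dimension $3k-1$, and $G=PGL_3$ acts on it freely.

\begin{lemma}\label{even}
If $d$ is even, then $N_{D-1,3}$ is acyclic.
\end{lemma}

\noindent
{\it Proof.} Any smooth cubic has a projective involution acting as $-1$ on $\V$. It acts as $-1$ on $\Sym^{D-1}\V$, so the orbit of any smooth cubic contributes nothing.

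The cubics in $\C P^2$ on which the Aronhold invariant of degree four does not vanish form an affine variety. It consists of all cycles and of the smooth cubics with $j$-invariant different from $0$. Let ${\mathcal B}$ be the union of the varieties $B(C)$ over these cubics. It is the complement of the discriminant hypersurface in a projective bundle over an affine base. This hypersurface has positive degree on the fibers, so ${\mathcal B}$ is affine.

The group $G$ acts on ${\mathcal B}$ with finite stabilizers, because each of our divisors contains a projective frame. So ${\mathcal B}/G$ is an affine orbifold of dimension $D$. By Artin vanishing and Poincar\'e duality, $\bar H_q({\mathcal B}/G,\pm\Q)=0$ for $q<D$.

On the other hand, only the cycles contribute to this homology. The stabilizer in $G$ of a cycle of $s$ curves has complex dimension $s-1$. By (\ref{top}), such a cycle contributes only in degrees at most $D-s$. Hence $\bar H_*({\mathcal B}/G,\pm\Q)=0$.

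By Lemma \ref{circ}, the homology of $N_{D-1,3}$ is, up to a shift, $\bar H_*(P\times_G{\mathcal B},\pm\Q)$. This variety is fibered over the orbifold ${\mathcal B}/G$ with fiber $P$, so the last group vanishes. \hfill$\Box$
\medskip

\noindent
{\it Proof of Theorem \ref{t2}.} Let ${\mathcal U}$ be the variety of smooth plane cubics in $X$. It has complex dimension $3k$ and is fibered, with fiber $P$, over the stack of smooth cubics in $\C P^2$ modulo $G$. This stack differs from the moduli stack of elliptic curves only by the finite group of translations of order three, which acts trivially on $\V$.

For $a>0$, the cohomology $H^*(SL_2({\mathbb Z}),\Sym^a\V)$ vanishes if $a$ is odd. If $a$ is even, it lies in degree one. By the Eichler--Shimura theorem (see \cite{zucker}) it is then, up to a twist, an extension of a one-dimensional Tate structure by ${\mathbb S}_{a+2}$. Hence
$$\bar H_q({\mathcal U},\Sym^a\V)\simeq H^1(SL_2({\mathbb Z}),\Sym^a\V)\otimes H^{6k-1-q}(P)(3k).$$

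Exactly one of the two exponents in Lemma \ref{smooth} is even, and it equals $w-2$. So the contribution of smooth cubics begins at the level
$$\iota_0=2n(D-1)-(2D-1)-(6k-1)$$
for odd $d$, and at the level $2nD-(2D+2)-(6k-1)=\iota_0+2n-3$ for even $d$. In both cases this level is $\iota$.

The cycles of $s$ curves form a variety of complex dimension $3k-s$. By Lemma \ref{cycle} and (L), their contribution in rank $D-1+r$ has level at least
$$\iota_0+s+(2n-4)r.$$
This is at least $\iota$ unless $d$ is even and $r=0$, and that case is covered by Lemma \ref{even}. By (\ref{kos2}) and Lemma \ref{crude}, $\tilde A(X)$ has no homology of level less than $\iota$. So the map (\ref{res}) is bijective for $i<\iota$.

Now apply statement 1 of Proposition \ref{ss}, the second sequence in (\ref{kos2}), and Proposition \ref{curves}. Below the level $8(n-1)d-O(1)$, the classes of odd weight in the initial terms form a Tate twist of
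$${\mathbb S}_w\otimes H^*(P)\otimes H(\Lambda(X)).$$
After the twist in Proposition \ref{ss}, all classes in the last two factors have positive weight, except for the units. So the least odd weight $\mu$ occurs only in the single copy of ${\mathbb S}_w$ at the level $\iota$. The other copies have greater levels. Differentials preserve weights, so this copy survives, which proves statement 2. Since $s_w>0$ and $H^\iota(E_d(k,n))=0$, statement 1 is also proved.

The group $\V$ has weight $-1$. It follows that $\mu=\iota+D$ for odd $d$, and $\mu=\iota+D+2$ for even $d$. As $n\ge3$, we have
$$\mu=(6n-3)d+O(1)<8(n-1)d-O(1).$$
The weights of the group $H^i$ of a smooth variety are at least $i$. So in the entire cohomology of $R_d(k,n)$ the weight $\mu$ occurs only in degree $\iota$.

By a theorem of Katz \cite[Appendix]{HRV}, a variety with polynomial point count in almost all characteristics satisfies $\sum_i(-1)^ih^{p,q}(H^i_c)=0$ for all $p\ne q$. By Poincar\'e duality this fails for $R_d(k,n)$, which proves statement 3. \hfill$\Box$

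\section{On endomorphisms of projective spaces}

The next statement is an instance of the Leray--Hirsch principle of Peters and Steenbrink \cite{PS}. For $k=2$ it is in \cite{BFN}.

\begin{proposition}\label{LH}
For $d\ge2$ there is an isomorphism of graded spaces
$$H^*(R_d(k,k))\simeq H^*(GL_k)\otimes H^*(M_d(k)).$$
\end{proposition}

\noindent
{\it Proof.} The group $GL_k$ acts on $R_d(k,k)$ by conjugation, with finite stabilizers and geometric quotient $M_d(k)$, see \cite{levy}. So $H^*(M_d(k))$ is the equivariant cohomology of $R_d(k,k)$. It is enough to show that the Chern classes $c_i$ of the standard representation vanish in this ring, since they are the transgressions of the generators of $H^*(GL_k)$.

The equivariant cohomology of $R_d(k,k)\times\C P^{k-1}$ is a free module over this ring with basis $1,\zeta,\dots,\zeta^{k-1}$, where $\zeta=c_1(\OO(1))$ and $\sum c_i\zeta^{k-i}=0$. The universal system is a nowhere vanishing section of $\C^k\otimes\OO(d)$. So the Euler class $\sum c_i(d\zeta)^{k-i}$ also vanishes. Subtracting $d^k$ times the first relation, we get $(d^{k-i}-d^k)c_i=0$ for all $i\ge1$. \hfill$\Box$
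\medskip

\noindent
{\it Proof of Theorem \ref{t3}.} Let $d_0$ be such that Theorem \ref{t2} holds for $k=n=3$ and all $d\ge d_0$. For a variety $Y$, let $b_l(Y)$ be the sum of the Hodge numbers $h^{p,q}$ of $H^*(Y)$ with $p-q=l$.

If $\C^*$ acts on $Y$ with fixed locus $Y'$, then $b_l(Y)\ge b_l(Y')$. Indeed, by the localization theorem the equivariant cohomology of $Y$ coincides in high degrees with $H^*(Y')[u]$. It is also the limit of a spectral sequence with initial term $H^*(Y)[u]$, and $u$ has type $(1,1)$.

Let $k=k_1+k_2$. Let $\C^*$ act on the variables with weight $0$ on the first $k_1$ of them and weight $1$ on the rest. Let it act on the target $\C^n$ with weight $0$ on the first $k_1$ coordinates, weight $d$ on the next $k_2$, and weight $-1$ on the last $n-k$. The fixed locus of the induced action on $R_d(k,n)$ is $R_d(k_1,k_1)\times R_d(k_2,k_2)$.

Iterating, we see that the numbers $b_l(R_d(k,n))$ are not less than those of
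$$R_d(3,3)^{\lfloor k/3\rfloor}\times R_d(k',k'),\qquad k'=k-3\lfloor k/3\rfloor.$$
By Theorem \ref{t2}, $b_{w-1}(R_d(3,3))>0$. So $H^*(R_d(k,n))$ is not of Tate type.

By Theorem \ref{t2} and Proposition \ref{LH}, the reduced cohomology of $M_d(3)$ vanishes below degree $\iota$, and in this degree its dimension is at least $2s_w$. Hence $\dim H^*(R_d(3,3))\ge8(1+2s_w)$. Also $\dim H^*(R_d(k',k'))\ge2^{k'}$. Since $\dim H^*(V_k(\C^n))=2^k$, the inequality follows. \hfill$\Box$
\medskip

Corollary \ref{dyn} follows from Proposition \ref{LH} and Theorems \ref{t2} and \ref{t3} with $n=k$. \hfill$\Box$

\end{document}
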